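\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\MZ{{\mathbb{Z}}}
\def\CF{{\mathcal{F}}}
\def\CN{{\mathcal{N}}}
\def\CS{{\mathcal{S}}}
\def\CT{{\mathcal{T}}}

\DeclareMathOperator{\CPr}{\mathbf{CP}}
\DeclareMathOperator{\SCP}{\mathbf{SCP}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Pol}{Pol}
\newcommand{\PSPACE}{\mathrm{PSPACE}}
\newcommand{\gp}[1]{{\left\langle #1 \right\rangle}}
\newcommand{\Set}[2]{\left\{\, #1 \;\middle|\; #2 \,\right\}}

\title[Conjugacy problem in groups of bounded automata]{Decidability and complexity of the conjugacy problem in level-transitive groups of bounded automata}
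\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the conjugacy problem and the simultaneous conjugacy problem are decidable in every finitely generated level-transitive group of bounded automata. This covers the iterated monodromy groups of all post-critically finite polynomials. We also show that for self-replicating regular branch groups of bounded automata the conjugacy problem is in $\PSPACE$, and that for one such group it is $\PSPACE$-complete.
\end{abstract}

\maketitle

\section{Introduction}

Most of the groups acting on rooted trees that have been studied in detail are generated by \emph{bounded automata}, a notion due to Sidki \cite{Sidki}. Examples are the first Grigorchuk group $\Gamma$, the Gupta--Sidki groups, the Basilica group, the Hanoi Towers group on three pegs, and the iterated monodromy groups of post-critically finite polynomials, see \cite{Nek}. All of these act transitively on the levels of the tree. Every finitely generated group of bounded automata lies in a contracting group, see \cite{BN}, so its word problem can be solved in polynomial time. Conjugacy, on the other hand, has been understood only for particular groups and families. We study it in the following two forms.

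\medskip\noindent
\textbf{Conjugacy problem, $\CPr(G)$.}
The input is a pair $g,h\in G$. The question is whether $x^{-1}gx=h$ for some $x\in G$.

\medskip\noindent
\textbf{Simultaneous conjugacy problem, $\SCP(G)$.}
The input is a list of pairs $g_i,h_i\in G$, $i=1,\ldots,k$. The question is whether a single $x\in G$ satisfies $x^{-1}g_ix=h_i$ for all $i$.

\medskip
Our main result, Theorem \ref{th:main}, is that $\SCP(H)$, and hence $\CPr(H)$, is decidable for \emph{every finitely generated level-transitive group $H$ of bounded automata} and for every subgroup of finite index in it. The group is not assumed to be self-similar, branch, or torsion. To our knowledge the question was open even for iterated monodromy groups of post-critically finite polynomials.

Our second result, Theorem \ref{th:pspace}, determines the worst-case complexity in the class of self-replicating regular branch groups of bounded automata, which contains $\Gamma$. The problem $\CPr(G)$ is in $\PSPACE$ for every such $G$, and \emph{there is such a group for which it is $\PSPACE$-complete}. So, unless $\mathrm P=\PSPACE$, the fast algorithms known for $\Gamma$ do not extend even to this class.

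Let us describe what was known. Leonov \cite{Leonov} and Rozhkov \cite{Rozhkov} solved $\CPr(\Gamma)$. Lysenok, Myasnikov and Ushakov \cite{LMU} solved it in polynomial time, and Modi, Seedhom and Ushakov \cite{MSU} in linear time. Wilson and Zalesskii \cite{WZ} and Grigorchuk and Wilson \cite{GW} treated certain classes of branch groups. Grigorchuk and \.Zuk \cite{GZ} treated the Basilica and the Brunner--Sidki--Vieira groups.

The closest general result is due to I.~Bondarenko, N.~Bondarenko, Sidki and Zapata \cite{BBSZ}. They proved that simultaneous conjugacy of bounded automata is decidable in the full automorphism group of the tree and in the group $\Pol(0)$ of all bounded automata. This is sometimes quoted as a theorem about the finitely generated subgroups of $\Pol(0)$, for instance in the introduction of \cite{BS}. However, it only produces a conjugator in $\Pol(0)$, and decidability of the conjugacy problem does not pass to subgroups. Keeping the conjugator inside a given subgroup is the main difficulty below.

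On the negative side, the conjugacy problem is undecidable in some automaton groups \cite{SV} and in some branch groups with solvable word problem \cite{BS}. An automaton group can have a $\PSPACE$-complete word problem \cite{WW}, whereas in our example the word problem is easy. The hardness of conjugacy in contracting groups is also of interest in cryptography, see \cite{KMS}; our lower bound concerns the worst case only.

The algorithms of \cite{LMU,MSU} compute the set $Q(u,v)$ of conjugators modulo a branching subgroup $K$ of index $16$ in $\Gamma$. They do so recursively, and the recursion ends because words get shorter. In general there is no obvious candidate for $K$, and words need not get shorter. We show that, unless $H$ is virtually abelian, it is assembled from copies of a group $L$ with a branching subgroup $K$ such that $L/K$ is virtually nilpotent. The $Q$-sets are then cosets in $L/K$. They satisfy a finite system of equations, which may be circular, and we compute them as a least fixed point. For the lower bound we make the recursion shuffle decks of cards, and simulate a linear bounded automaton by shuffles.

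Our results have two limitations. We do not settle the case of groups that are not level-transitive. Also, the algorithm of Theorem \ref{th:main} uses finite data that depend on the group, and we prove no bound on its running time.

Section \ref{se:preliminaries} fixes the notation. The groups $L$ and $K$ are constructed in Section \ref{se:splitting}, and the algorithm is given in Section \ref{se:conjugacy}. Section \ref{se:complexity} deals with complexity.

\section{Preliminaries: groups of bounded automata}
\label{se:preliminaries}

\subsection{Bounded automata}

Let $X$ be an alphabet with $d\ge2$ letters and let $\CT=X^\ast$ be the rooted tree of words. Its boundary $\partial\CT=X^\omega$ carries the uniform probability measure $\mu$. The set $[v]=vX^\omega$ is the \emph{cylinder} of a vertex $v$, and its \emph{level} is the length of $v$. Groups act on the left. The \emph{section} $g|_v$ of $g\in\Aut(\CT)$ is defined by $g(vw)=g(v)\,g|_v(w)$, so that
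$$
(gh)|_v=g|_{h(v)}\,h|_v.
$$
An automorphism $g$ is a \emph{bounded automaton} if it has finitely many sections and the number of $v\in X^n$ with $g|_v\ne1$ is bounded independently of $n$. Bounded automata form a group $\Pol(0)$ with decidable word problem.

Let $H\le\Pol(0)$ be finitely generated, and let $\widetilde H$ be the finitely generated group generated by the sections of its elements. By \cite{BN}, the group $\widetilde H$ is \emph{contracting}. This means that there is a finite set $\CN$, the \emph{nucleus}, such that for each $g\in\widetilde H$ we have $g|_v\in\CN$ for all sufficiently long $v$. Include $\CN$ in the generating set of $\widetilde H$, and cut words into subwords of length at most two. This gives an $r_0$ such that word lengths satisfy
\begin{equation}\label{eq:contraction}
\bigl|\,g|_v\bigr|\le\tfrac12(|g|+1)\qquad\mbox{for all } g\in\widetilde H \mbox{ and all $v$ of length at least } r_0.
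\end{equation}

For $H\le\Aut(\CT)$, let $H_v$ be the stabilizer of a vertex $v$ and $\St_H(n)$ the pointwise stabilizer of $X^n$. Denote the kernel and the image of the homomorphism $g\mapsto g|_v$ on $H_v$ by
$$
H^v=\Set{g\in H_v}{g|_v=1},\qquad H(v)=\Set{g|_v}{g\in H_v}.
$$
For $\xi\in\partial\CT$, let $H^\xi$ be the union of the increasing chain of subgroups $H^v$, where $v$ runs over the prefixes of $\xi$.

Since $H$ acts by isometries, its orbit closures partition $\partial\CT$. The group is \emph{level-transitive} if it is transitive on each $X^n$, that is, if there is only one orbit closure. In this case all groups $H(v)$ are level-transitive. Also, a subgroup of finite index in $H$ has finitely many orbit closures, so they are clopen.

\subsection{Blocks}

A \emph{block} of $H$ is a nonempty clopen set $U\subseteq\partial\CT$ whose translates $gU$, $g\in H$, are pairwise equal or disjoint. We write $H_U$ for its stabilizer and $H_U|_U$ for the group induced on $U$. A vertex $v$ \emph{meets} $U$ if $[v]\cap U\ne\emptyset$; in this case $H^v\le H_U$. If $H$ is level-transitive, then $U$ has $1/\mu(U)$ translates and $U$ is an orbit closure of $H_U$. Hence $H_U$ permutes transitively the vertices of any given level that meet $U$.

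We say that $U$ has \emph{width} $k$ at level $n$ if it is a union of $k$ cylinders $[u_1],\ldots,[u_k]$ of level $n$. We then call $g|_{u_1},\ldots,g|_{u_k}$ the \emph{sections of $g$ on $U$}. The numbering of the cylinders identifies $H_U|_U$ with a subgroup of $\Aut(\CT)\wr\Sym(k)$.

A path in a Schreier graph is \emph{simple} if its edges start at pairwise distinct vertices. A choice of a spanning tree shows that the stabilizer of a vertex is generated by elements that are read along concatenations of three simple paths. We call them \emph{Schreier generators}.

\begin{lemma}\label{le:walks}
Let $H$ be generated by a finite symmetric set $S\subseteq\Pol(0)$. There is a finite set $E\subseteq\widetilde H$ with the following property. Let $U$ be a block of width $k$ at level $n$. Let $g$ be read along a concatenation of at most three simple paths, starting at $U$, in the Schreier graph on the translates of $U$. Then the sections of $g$ on $U$ belong to $E$.

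Consequently, for each $k$ only finitely many subgroups of $\Aut(\CT)\wr\Sym(k)$ have the form $H_U|_U$. In particular, there are finitely many groups $H(v)$.
\end{lemma}

\begin{proof}
Let $A$ bound, for all $n$, the number of pairs $(s,v)\in S\times X^n$ with $s|_v\ne1$. Distinct translates of $U$ are disjoint. So along a simple path a cylinder of $U$ leaves each vertex of $X^n$ at most once, and collects at most $A$ nontrivial sections. Let $E$ consist of the products of at most $3A$ sections of elements of $S$. The group $H_U|_U$ is generated by a subset of the finite set $E^k\times\Sym(k)$, which gives the last claims.
\end{proof}

\subsection{Splittings}

For an element $g$ of a wreath product $L\wr\Sym(Z)$ we write $g(z)$ for the image of $z\in Z$ and $g_z\in L$ for the coordinate at $z$. Thus $(gh)_z=g_{h(z)}h_z$. A \emph{splitting} of a group $L$ is an injective homomorphism
$$
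\psi:L\to L\wr\Sym(Y),\qquad 2\le|Y|<\infty.
$$
Its iterates $L\to L\wr\Sym(Y^m)$ are splittings too. They define $g(y)$ and $g_y$ for all words $y\in Y^\ast$.

Let $\Delta\le L\times L$. Suppose that $y',y\in Y^m$ are such that, for $(g,h)\in\Delta$, we have $g(y')=y'$ if and only if $h(y)=y$. Then we call
\begin{equation}\label{eq:descendant}
\Delta_{y',y}=\Set{(g_{y'},h_y)}{(g,h)\in\Delta,\ h(y)=y}\le L\times L
\end{equation}
a \emph{descendant} of $\Delta$, and a \emph{child} if $m=1$. A descendant of a descendant is a descendant. If $\Delta$ is finitely generated, then so are its descendants. The same formula defines the children of a subgroup of $(L\wr\Sym(Z))^2$.

\subsection{Quoted results}

We use the following known facts.
\begin{itemize}
\item[(F1)] A finitely generated group with finite commutator subgroup is virtually abelian. A finite conjugation-invariant set of elements of finite order generates a finite subgroup (Dietzmann's lemma).
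\item[(F2)] If, for some finite generating set of a group and some $\rho\ge1$, the ball of radius $\rho$ has fewer than $\rho(\rho+1)/2$ elements, then the group is virtually cyclic. Indeed, for some $m\ge1$ the sphere of radius $m$ has at most $m$ elements, and the theorem of Wilkie and van den Dries \cite{WvdD} applies.
\item[(F3)] In a finitely generated virtually nilpotent group every subgroup is generated by a bounded number of elements, and ascending chains of subgroups stabilize. Membership in a subgroup is decidable, and generators of the intersection of two subgroups are computable \cite{BCRS}. A product of two subgroups is closed in the profinite topology \cite{LW}. Hence one can decide whether a coset meets a subgroup and, if it does, compute the intersection, which is a coset.
\end{itemize}

\section{Splitting a level-transitive group}
\label{se:splitting}

In this section we construct the data on which the algorithm runs. They are collected in Theorem \ref{th:structure}.

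\subsection{Sets with small boundary}

In this subsection $H\le\Pol(0)$ is any group with a finite symmetric generating set $S$. It is well known that its Schreier graphs contain large sets with bounded boundary, cf.\ \cite{JNS}. We need the following form of this fact. For other uses of small cuts to restrict subgroups of branch groups, see \cite{MNZ}.

Enlarge the set $E$ of Lemma \ref{le:walks} so that it contains the nucleus of $\widetilde H$. A coset $gH^v$ is determined by the pair $(g(v),g|_v)$, so the set
$$
\Sigma_v=\Set{gH^v}{g\in H,\ g|_v\in E}\subseteq H/H^v
$$
is finite.

\begin{lemma}\label{le:tiles}
There is an integer $C\ge1$ such that the following holds.
\begin{itemize}
\item[(a)] For every vertex $v$ we have $|\Sigma_v|\ge|Hv|$.
\item[(b)] For $g\in H$ and $\xi\in\partial\CT$ we have $gH^v\in\Sigma_v$ for all long prefixes $v$ of $\xi$.
\item[(c)] Let $H^v\le P\le H$, and consider a simple path in the Schreier graph of $H/P$. At most $C$ of its lifts to $H/H^v$ contain an edge leaving $\Sigma_v$.
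\end{itemize}
\end{lemma}

\begin{proof}
Item (a) follows from Lemma \ref{le:walks}, and (b) from $\CN\subseteq E$. If the edge from $gH^v$ to $sgH^v$ leaves $\Sigma_v$, then $s|_{g(v)}\ne1$. So at most $A|E|$ edges leave $\Sigma_v$, with $A$ as in the proof of Lemma \ref{le:walks}. Distinct lifts of a simple path have no directed edge in common, and (c) follows.
\end{proof}

\begin{lemma}\label{le:normal}
Let $N$ be a normal subgroup of $H$ and let $\xi\in\partial\CT$.
\begin{itemize}
\item[(a)] If the orbit $N\xi$ is finite, then $N$ acts on the closure of $H\xi$ as a finite group.
\item[(b)] If $N\xi$ is infinite, then for all long prefixes $v$ of $\xi$ the subgroup $NH^v$ has finite index in $H$, and $N(v)$ has finite index in $H(v)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For large $n$ the group $\St_N(n)$ fixes $\xi$. It is normal in $H$, so it fixes every point of the closure of $H\xi$.

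(b) Put $P=NH^\xi$ and suppose that $[H:P]=\infty$. Since $N\xi$ is infinite, $P$ contains $C+1$ distinct cosets $p_iH^\xi$. For a long prefix $v$ of $\xi$ the cosets $p_iH^v$ are distinct elements of $\Sigma_v$. Take a simple path in $H/P$ from $P$ to a vertex outside the finite image of $\Sigma_v$. Its $C+1$ lifts starting at the points $p_iH^v$ all leave $\Sigma_v$, contrary to Lemma \ref{le:tiles}(c).

So $P$ has finite index. It is therefore finitely generated, and it equals $NH^v$ for all long prefixes $v$ of $\xi$. Then $N_vH^v=P\cap H_v$ has finite index in $H_v$, and it remains to take sections at $v$.
\end{proof}

\subsection{Almost normal subgroups}

For the rest of Section \ref{se:splitting}, the group $H\le\Pol(0)$ is \emph{finitely generated, level-transitive, and not virtually abelian}. The groups $H(v)$ have the same properties. Indeed, they are conjugate in $\Aut(\CT)$ for $v\in X^n$, and $\St_H(n)$ embeds in their direct product.

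Call $R\le H$ \emph{almost normal} if its normalizer has finite index. The groups $H^v$ are examples. Put
$$
\Lambda(R)=\Set{\xi\in\partial\CT}{R\xi\mbox{ is infinite}}.
$$
This set does not change when $R$ is replaced with a subgroup of finite index.

\begin{lemma}\label{le:Lambda}
Let $R$ and $R'$ be almost normal subgroups of $H$.
\begin{itemize}
\item[(a)] The set $\Lambda(R)$ is clopen, and $R$ acts on its complement as a finite group. In particular, $R$ is infinite if and only if $\Lambda(R)\ne\emptyset$.
\item[(b)] If $\xi\in\Lambda(R)$, then $R(v)$ has finite index in $H(v)$ for all long prefixes $v$ of $\xi$. The closure of $R\xi$ is open.
\item[(c)] $\Lambda(R\cap R')=\Lambda(R)\cap\Lambda(R')$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Lemma \ref{le:normal} to the normalizer of $R$, which has finitely many orbit closures. This gives (a) and the first claim of (b). The group $R(v)$ has finite index in a level-transitive group, so its orbit closures are open. Thus the closure of $R\xi$ is a neighborhood of $\xi$, and likewise of each of its points.

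(c) Let $\xi\in\Lambda(R)\cap\Lambda(R')$. Passing to subgroups of finite index, we may assume that $R$ and $R'$ normalize each other, so that $[R,R']\le R\cap R'$. For a long prefix $v$ of $\xi$, the group $R(v)\cap R'(v)$ has finite index in $H(v)$. By (F1) its commutator subgroup is infinite, and this subgroup lies in $(R\cap R')(v)$. So elements of $R\cap R'$ have infinitely many different restrictions to every neighborhood of $\xi$. By (a), $\xi\in\Lambda(R\cap R')$. The opposite inclusion is clear.
\end{proof}

For the Basilica group the conclusion about $L/N$ in the next lemma was obtained, in another way, by Francoeur \cite{Fr}.

\begin{lemma}\label{le:quotients}
Let $U$ be a block, let $L=H_U|_U$, and let $N$ be an infinite normal subgroup of $L$. Then all orbits of $N$ in $U$ are infinite and have open closures, and $L/N$ is virtually nilpotent.
\end{lemma}

\begin{proof}
Let $R$ be the preimage of $N$ in $H_U$. The closed $H_U$-invariant set $\Lambda(R)$ meets $U$, so it contains $U$. Lemma \ref{le:Lambda}(b) gives the claim about orbits.

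Write $U=[u_1]\cup\dots\cup[u_k]$ with $u_i\in X^n$ and $n$ large. By Lemma \ref{le:normal}(b), the group $RH^{u_i}$ has finite index in $H_U$ for some $i$, and then for all $i$ by transitivity. So the groups $M_i=H^{u_i}\cap\St_H(n)$ have images of finite index in $L/N$. They are normal in $\St_H(n)$. Hence $[\ldots[M_1,M_2],\ldots,M_k]$ lies in $\bigcap M_i$, which acts trivially on $U$. Therefore the intersection of the images of the $M_i$ is a nilpotent subgroup of finite index in $L/N$.
\end{proof}

\subsection{Rigid blocks}

Say that a level $n$ is \emph{tight} for a block $U$ if $\Lambda(H^u)\cap U=\emptyset$ for one, and hence every, vertex $u\in X^n$ that meets $U$. Then $H^u$ acts on $U$ as a finite group. The averaging in the next proof is that of Coulhon and Saloff-Coste \cite{CSC}.

\begin{lemma}\label{le:tight}
There is a constant $M_0$ such that $d^n\mu(U)\le M_0$ whenever $n$ is tight for a block $U$.
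\end{lemma}

\begin{proof}
Let $u\in X^n$ meet $U$. The map $gH^u\mapsto gU$ sends $\Sigma_u$, which has at least $d^n$ elements, to the $1/\mu(U)$ translates of $U$. So there is a translate $U'=g_0U$ such that the set $\Sigma'$ of elements of $\Sigma_u$ over $U'$ has cardinality $M\ge d^n\mu(U)$.

The level $n$ is tight for $U'$ as well. By (F1), the groups $H^w|_{U'}$, where $w\in X^n$ meets $U'$, generate a finite normal subgroup $\Phi$ of $H_{U'}|_{U'}$. Let $P$ be the quotient by $\Phi$. The fiber of $H/H^u$ over $U'$ is isomorphic to $H_{U'}/H^{g_0(u)}$ as an $H_{U'}$-set, so it maps equivariantly onto $P$. Let $f(p)$ be the number of elements of $\Sigma'$ over $p\in P$. The function $f$ has sum $M$, and its support has at most $M$ points.

If $t$ is a Schreier generator of $H_{U'}$, then $|t\Sigma'\setminus\Sigma'|\le3C$ by Lemma \ref{le:tiles}(c). Hence the left translate $tf$ satisfies $\|tf-f\|_1\le6C$. Generate $P$ by the images of the Schreier generators and their inverses. Let $B$ be the ball of radius $\rho=\lfloor M/(12C)\rfloor$, and put
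$$
F=\frac1{|B|}\sum_{b\in B}bf.
$$
Then $\|F-f\|_1\le6C\rho\le M/2$, and $F\le M/|B|$ everywhere. Summing $F$ over the support of $f$ gives $M/2\le M^2/|B|$. Therefore
$$
|B|\le2M<24C(\rho+1).
$$
If $\rho\ge48C$, then $P$ is virtually cyclic by (F2), and so is $H_{U'}|_{U'}$. This is impossible, because $H(w)$ is a quotient of a subgroup of $H_{U'}|_{U'}$ whenever $[w]\subseteq U'$. So $\rho<48C$, and we may take $M_0=576C^2$.
\end{proof}

A block $U$ is \emph{rigid} if $U=\Lambda(R)$ for an almost normal subgroup $R$. For example, $\partial\CT$ is rigid. Cylinders need not be rigid, since $H$ may act diagonally on several subtrees. The next proposition bounds the extent of this phenomenon.

\begin{proposition}\label{pr:rigid}
\begin{itemize}
\item[(a)] Every rigid block contains rigid blocks of arbitrarily small measure.
\item[(b)] There is a constant $W$ such that every rigid block has width at most $W$ at some level.
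\end{itemize}
\end{proposition}

\begin{proof}
Let $U=\Lambda(R)$ be a rigid block.

(a) Fix $m$. For $B\subseteq X^m$ consider the almost normal subgroup
$$
R_B=\Set{g\in\St_H(m)}{g|_w=1\mbox{ for all }w\in X^m\setminus B}.
$$
We have $R_B\cap R_{B'}=R_{B\cap B'}$ and $gR_Bg^{-1}=R_{gB}$. Choose a minimal $B$ for which $U'=U\cap\Lambda(R_B)$ is nonempty. If $gU'$ meets $U'$, then $gU=U$, and $U\cap\Lambda(R_{B\cap gB})\ne\emptyset$ by Lemma \ref{le:Lambda}(c). So $gB=B$ and $gU'=U'$. Thus $U'=\Lambda(R\cap R_B)$ is a rigid block.

If $u\in X^m$ meets $U'$, then $u\in B$, and
$$
\Lambda(H^u)\cap U'=U\cap\Lambda(R_{B\setminus\{u\}})=\emptyset
$$
by minimality. So $m$ is tight for $U'$, and $\mu(U')\le M_0d^{-m}$.

(b) The level $0$ is tight for $U$, and by Lemma \ref{le:tight} there is a largest tight level $n$. Take $u\in X^n$ and $x\in X$ such that $ux$ meets $U$. By Lemma \ref{le:Lambda}, the group $R\cap H^{ux}$ is infinite, while $R\cap H^u$ is finite. So $R\cap H^{ux}$ acts on $[u]$ as an infinite group. Therefore it has an infinite orbit through some point $u\eta$, and this point lies in $\Lambda(R)=U$.

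Put $G=H(u)$. The sections at $u$ of the elements of $H^{ux}$ form the group $G^x$, so the orbit $G^x\eta$ is infinite. Since $H^{ux}\le H_U$, the set $U$ contains $u\cdot\overline{G^x\eta}$. By Lemma \ref{le:Lambda} applied to $G$, the closures of the infinite orbits of $G^x$ form a partition of a compact set into open sets, so there are finitely many of them. By Lemma \ref{le:walks} there are finitely many pairs $(G,x)$. Hence there is a $c>0$, depending only on $H$, with
$$
\mu(U\cap[u])\ge c\,d^{-n}.
$$
By transitivity this holds for every $u\in X^n$ that meets $U$. By Lemma \ref{le:tight} there are at most $M_0/c$ such vertices.

For each of them $U\cap[u]=uO$, where $O$ is a block of $H(u)$ of measure at least $c$. So $O$ is an orbit closure of a subgroup of index at most $1/c$ in $H(u)$. There are finitely many groups $H(u)$, each has finitely many such subgroups, and each subgroup has finitely many orbit closures. Thus all possible sets $O$ are unions of cylinders of one level $r$, independent of $U$. It follows that $U$ has width at most $d^rM_0/c$ at level $n+r$.
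\end{proof}

\subsection{The group $L$}
\label{se:L}

By Proposition \ref{pr:rigid} there is a nested sequence of rigid blocks of width at most $W$ whose measures tend to $0$. Their levels tend to infinity. By Lemma \ref{le:walks}, infinitely many of them have the same width $k$ and define the same subgroup of $\Aut(\CT)\wr\Sym(k)$. Choose two of these,
$$
U=[u_1]\cup\dots\cup[u_k]\ \supsetneq\ V=[v_1]\cup\dots\cup[v_k],
$$
at levels $n$ and $n+r$, where $r\ge r_0$. Define $\iota:U\to V$ by $\iota(u_i\eta)=v_i\eta$, and put $L=H_U|_U$. Then $L$ is finitely generated and has decidable word problem, and
\begin{equation}\label{eq:iota}
\iota^{-1}(H_V|_V)\,\iota=L.
\end{equation}
By induction, $V_m=\iota^m(U)$ is a block of $H$ of width $k$ at level $n+mr$, and \eqref{eq:iota} holds with $\iota^m$ and $V_m$ in place of $\iota$ and $V$.

Call a map $t\iota^m:U\to U$, where $t\in L$, a \emph{chart} of depth $m$. By \eqref{eq:iota}, a composition of charts is a chart. Also, two charts of depth $m$ have the same image if and only if they differ by right multiplication by an element of $L$.

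Let $Y$ be the set of $L$-translates of $V$. For each $y\in Y$ fix a chart $\iota_y=t_y\iota$ with image $y$. The formula
$$
g\,\iota_y=\iota_{g(y)}\,g_y
$$
defines a splitting $\psi:L\to L\wr\Sym(Y)$. For a word $y=y_1\ldots y_m$ put $\iota_y=\iota_{y_1}\cdots\iota_{y_m}$ and $U_y=\iota_y(U)$. The same formula then holds for words, and the sets $U_y$, $y\in Y^m$, are the $L$-translates of $V_m$. The properties of charts give:
\begin{equation}\label{eq:replicating}
\parbox{0.8\textwidth}{for all $y,y'\in Y^m$ and $\ell\in L$ there is $g\in L$ with $g(y)=y'$ and $g_y=\ell$.}
\end{equation}

Item (b) below is a version for subgroups of the finiteness of orbit-signalizers in \cite{BBSZ}.

\begin{proposition}\label{pr:finite}
\begin{itemize}
\item[(a)] There is a finite set $\CN_L\subseteq L$ such that for each $g\in L$ we have $g_y\in\CN_L$ for all long words $y$.
\item[(b)] The descendants of a finitely generated subgroup $\Delta\le L\times L$ lie in finitely many conjugacy classes of subgroups of $L\times L$.
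\end{itemize}
\end{proposition}

\begin{proof}
For $g\in L$ let $\|g\|$ be the largest word length in $\widetilde H$ of a section of $g$ on $U$. This function is subadditive, and it is bounded only on finite sets.

(a) For $y\in Y$, the sections of $g_y$ on $U$ are the sections of $t_{g(y)}^{-1}gt_y$ on $V$. By \eqref{eq:contraction}, $\|g_y\|\le\frac12\|g\|+c$ for a constant $c$. Take $\CN_L=\Set{g}{\|g\|\le2c+1}$.

(b) Lift the components of a finite symmetric generating set of $\Delta$ to $H_U$. Consider a descendant $\Delta_{y',y}$ with $y',y\in Y^m$. The group $\Delta$ acts on the orbit of $U_{y'}$ through the first component and on the orbit of $U_y$ through the second. The two stabilizers coincide, so the two Schreier graphs are isomorphic. By Lemma \ref{le:walks}, the common stabilizer is generated by pairs $(g,h)$ such that the sections of $g$ on $U_{y'}$ and the sections of $h$ on $U_y$ lie in a finite set depending only on $\Delta$.

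By the same lemma for $H$, there are $t',t\in H$ that map $V_m$ to $U_{y'}$ and $U_y$ and whose sections on $V_m$ lie in $E$. They belong to $H_U$. Replacing the charts $\iota_{y'},\iota_y$ with $t'\iota^m,t\iota^m$ conjugates $\Delta_{y',y}$ in $L\times L$. The conjugate subgroup is generated by the pairs
$$
\bigl(\iota^{-m}t'^{-1}gt'\iota^m,\ \iota^{-m}t^{-1}ht\,\iota^m\bigr).
$$
The map $\iota^m$ only replaces prefixes. So $\|\cdot\|$ is bounded on the components of these pairs, independently of $m$, $y$ and $y'$. There are finitely many subgroups with such generators.
\end{proof}

\subsection{The branching subgroup}

For $y\in Y^m$ and $g\in L$, let $y\ast g$ be the homeomorphism of $U$ that equals $\iota_yg\iota_y^{-1}$ on $U_y$ and is the identity elsewhere. Put
$$
K_m=\Set{g\in L}{y\ast g\in L}.
$$
By \eqref{eq:replicating}, this subgroup is normal in $L$ and does not depend on $y\in Y^m$. Directly from the definition,
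\begin{equation}\label{eq:Km}
K_{m+j}=\Set{g\in L}{y\ast g\in K_j}\qquad(y\in Y^m).
\end{equation}
Hence $L=K_0\ge K_1\ge\cdots$, and $g\mapsto y\ast g$ induces an embedding of $K_m/K_{m+1}$ in $L/K_1$.

We use the standard double commutator argument, cf.\ \cite{Gr}. Let $N$ be normal in $L$, and let $g\in N$ move a word $y\in Y^m$. For $h,h'\in K_m$, the commutator $[g,y\ast h]=g(y\ast h)g^{-1}(y\ast h)^{-1}$ lies in $N$. It is supported on $U_y\cup U_{g(y)}$, and its coordinate at $y$ is $h^{-1}$. Its commutator with $y\ast h'$ is therefore $y\ast[h^{-1},h']$. Writing $K_m'$ for the commutator subgroup and using \eqref{eq:replicating}, we obtain:
\begin{equation}\label{eq:double}
\parbox{0.8\textwidth}{if a normal subgroup $N$ of $L$ acts nontrivially on $Y^m$, then $y\ast K_m'\le N$ for all $y\in Y^m$.}
\end{equation}
Every infinite normal subgroup of $L$ acts nontrivially on some $Y^m$. Indeed, its orbit closures are open by Lemma \ref{le:quotients}, while $\mu(U_y)$ tends to $0$ with the length of $y$.

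\begin{proposition}\label{pr:branching}
The group $K_\infty=\bigcap_mK_m$ is infinite.
\end{proposition}

\begin{proof}
We first show by induction that each $K_m$ is infinite. Let $V=\Lambda(R)$. If $K_m$ is infinite and $\widehat K_m$ is its preimage in $H_U$, then $\Lambda(\widehat K_m)\supseteq U$ by Lemma \ref{le:quotients}. So $\Lambda(\widehat K_m\cap R)=V$. By Lemma \ref{le:Lambda}(a), the group $K_m$ contains infinitely many elements supported on $V$. Hence $K_{m+1}$ is infinite by \eqref{eq:Km}. In particular, $L/K_1$ is virtually nilpotent.

Let $\delta(m)$ be the least $j$ such that $K_m$ acts nontrivially on $Y^j$. We claim that $\delta(m)=O(\log m)$. For a prime $p$ and a group $G$, let $s_p(G)$ be the supremum of the $i$ such that $(\MZ/p)^i$ is a quotient of a subgroup of $G$. This invariant is subadditive in extensions and additive in direct products, and it does not increase on passing to subgroups and quotients.

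Let $L_j$ be the permutation group induced by $L$ on $Y^j$. The group $L_{m+\delta(m)}$ contains a direct product of $|Y|^m$ copies of a nontrivial group, and all primes dividing its order are at most $|Y|$. So for some prime $p$ the nondecreasing sequence $a_j=s_p(L_j)$ is unbounded. The number $b=s_p(L/K_1)$ is finite by (F3). The image of $K_1$ in $L_j$ has $s_p\ge a_j-b$, and $L_{j+1}$ contains the direct product of $|Y|\ge2$ copies of this image. Hence
$$
a_{j+1}-2b\ge2(a_j-2b),
$$
so $a_j\ge c\,2^j$ for some $c>0$ and all large $j$. On the other hand, $s_p(L/K_m)\le mb$, because each $K_i/K_{i+1}$ embeds in $L/K_1$. If $K_m$ acts trivially on $Y^j$, then $a_j\le mb$. The claim follows.

Choose $m$ so large that $j=\delta(m)$ satisfies $j+\delta(m+j)\le m$. Take $g\in K_m$ moving some $y\in Y^j$, and take $h\in K_{m+j}$ acting nontrivially on $Y^{\delta(m+j)}$. Then $y\ast h\in K_m$ by \eqref{eq:Km}. The commutator $[g,y\ast h]$ fixes $y$ and has the coordinate $h^{-1}$ there, so it acts nontrivially on $Y^m$. Now \eqref{eq:double} with $N=K_m'$ gives $w\ast K_m'\le K_m'$ for all $w\in Y^m$. Thus $K_m'$ is infinite, and it lies in $K_{im}$ for every $i$.
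\end{proof}

\begin{theorem}\label{th:structure}
Let $H\le\Pol(0)$ be finitely generated, level-transitive, and not virtually abelian. Let $G$ be a subgroup of finite index in $H$. There exist a finitely generated group $L$ with decidable word problem, a splitting $\psi:L\to L\wr\Sym(Y)$, and a normal subgroup $K$ of $L$ with the following properties.
\begin{itemize}
\item[(i)] For a suitable finite generating set, $|g_y|\le\frac12(|g|+1)$ for all $g\in L$ and $y\in Y$.
\item[(ii)] $K^Y\le\psi(K)$, and $L/K$ is virtually nilpotent.
\item[(iii)] Every finitely generated subgroup of $L\times L$ has finitely many descendants up to conjugacy.
\item[(iv)] For some finite set $Z$, the group $G$ is isomorphic to a subgroup of $L\wr\Sym(Z)$ that contains $K^Z$.
\end{itemize}
\end{theorem}

\begin{proof}
Take $L$ and $\psi$ from Section \ref{se:L}, and put $K=K_\infty'$. By \eqref{eq:Km} we have $y\ast K_\infty\le K_\infty$ for all $y\in Y$, and hence $K^Y\le\psi(K)$. Some $g\in K_\infty$ moves a word $y$, and then $[g,y\ast h]\ne1$ for $1\ne h\in K_\infty$. So $K$ is nontrivial, and therefore infinite. Lemma \ref{le:quotients} now gives (ii), and Proposition \ref{pr:finite}(b) gives (iii).

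Let $N$ be the normal core of $G$ in $H$. Then $\Lambda(N)=\partial\CT$. As $U$ is rigid, Lemma \ref{le:Lambda} shows that the elements of $N$ supported on $U$ form an infinite group. Its restriction to $U$ is normal in $L$ and acts nontrivially on some $Y^m$. By \eqref{eq:double}, it contains $y\ast K$ for all $y\in Y^m$.

Let $Z$ be the set of $H$-translates of $V_m$. For $z\in Z$ choose $t_z\in H$ with $t_zV_m=z$, and put $\kappa_z=t_z\iota^m$. The formula $h\kappa_z=\kappa_{h(z)}h_z$ embeds $H$ in $L\wr\Sym(Z)$. The image of $N$ contains the copy of $K$ at the coordinate $V_m$. Since $N$ is normal and $H$ is transitive on $Z$, it contains $K^Z$. This proves (iv).

Finally, take a generating set of $L$ that contains $\CN_L$. Replace $\psi$ with an iterate for which all coordinates of all products of at most two generators lie in $\CN_L$. This gives (i) and preserves (ii) and (iii).
\end{proof}

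\section{Conjugacy problem in level-transitive groups}
\label{se:conjugacy}

\subsection{$Q$-sets}

Fix a splitting $\psi:L\to L\wr\Sym(Y)$ and a normal subgroup $K$ of $L$ with $K^Y\le\psi(K)$. Put $Q=L/K$. We denote images in $Q$ and in $Q\wr\Sym(Z)$ by a bar. Since $K^Y\le\psi(K)$, there is a well-defined homomorphism
$$
\lambda:\overline{\psi(L)}\to Q,\qquad\overline{\psi(x)}\mapsto\overline x.
$$
For a group $M$ and a subgroup $\Delta\le M\times M$ put
$$
C_M(\Delta)=\Set{x\in M}{gx=xh\mbox{ for all }(g,h)\in\Delta}.
$$
This set is either empty or a left coset of a subgroup. An instance of $\SCP(M)$ is positive exactly when $C_M(\Delta)\ne\emptyset$ for $\Delta=\gp{(g_1,h_1),\ldots,(g_k,h_k)}$. Following \cite{LMU,MSU}, for $\Delta\le L\times L$ we define
$$
Q(\Delta)=\overline{C_L(\Delta)}\subseteq Q.
$$

Now let $K^Z\le M\le L\wr\Sym(Z)$, and let $\Delta\le M\times M$ be finitely generated. Call $\pi\in\Sym(Z)$ \emph{admissible} if $g(\pi z)=\pi(h(z))$ for all $z\in Z$ and $(g,h)\in\Delta$. For such $\pi$ the children $\Delta_{\pi z,z}$ are defined by \eqref{eq:descendant}. Let $z_1,\ldots,z_t$ represent the orbits on $Z$ of the second projection of $\Delta$. For each $z$ in the orbit of $z_i$, fix $(g^z,h^z)\in\Delta$ with $h^z(z_i)=z$, taking the identity if $z=z_i$.

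For subsets $D_1,\ldots,D_t\subseteq Q$, let $\Theta_\pi(D_1,\ldots,D_t)$ be the set of elements of $Q\wr\Sym(Z)$ with permutation $\pi$ whose coordinates $q_z$ satisfy
\begin{equation}\label{eq:Theta}
q_{z_i}\in D_i,\qquad q_z=\overline{(g^z)_{\pi z_i}}\cdot q_{z_i}\cdot\overline{(h^z)_{z_i}}^{\,-1}\quad\mbox{for $z$ in the orbit of $z_i$}.
\end{equation}
If each $D_i$ is a left coset of a subgroup of $Q$, then $\Theta_\pi(D_1,\ldots,D_t)$ is a left coset of a subgroup of $Q^Z$. A representative and generators for it are read off from \eqref{eq:Theta}.

\begin{proposition}\label{pr:lifting}
We have
$$
\overline{C_M(\Delta)}=\bigcup_{\pi\ \mathrm{admissible}}\overline M\cap\Theta_\pi\bigl(Q(\Delta_{\pi z_1,z_1}),\ldots,Q(\Delta_{\pi z_t,z_t})\bigr).
$$
In particular, for $\Delta\le L\times L$ the set $Q(\Delta)$ is the image under $\lambda$ of the right-hand side for $M=\psi(L)$.
\end{proposition}

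\begin{proof}
Let $x\in L\wr\Sym(Z)$ have permutation $\pi$. The equations $gx=xh$, $(g,h)\in\Delta$, say that $\pi$ is admissible and that
\begin{equation}\label{eq:coordinates}
g_{\pi z}\,x_z=x_{h(z)}\,h_z\qquad\mbox{for all }(g,h)\in\Delta,\ z\in Z.
\end{equation}
Regard $((g,h),z)$ as an arrow from $z$ to $h(z)$. The arrows that satisfy \eqref{eq:coordinates} are closed under composition and inversion. So it suffices to check \eqref{eq:coordinates} for the loops at the points $z_i$ and for the arrows $((g^z,h^z),z_i)$. This gives the conditions
$$
x_{z_i}\in C_L(\Delta_{\pi z_i,z_i}),\qquad x_z=(g^z)_{\pi z_i}\,x_{z_i}\,(h^z)_{z_i}^{-1}.
$$
Hence the images of the solutions with permutation $\pi$ form the set $\Theta_\pi(\cdots)$ in the statement. Finally, $x\in M$ if and only if $\overline x\in\overline M$, because $K^Z\le M$.
\end{proof}

\subsection{The algorithm}

Let $G$, $L$, $\psi$ and $K$ be as in Theorem \ref{th:structure}, and regard $G$ as a subgroup of $L\wr\Sym(Z)$. The algorithm stores the images of the generators of $G$ in $L\wr\Sym(Z)$, the images of the generators of $L$ under $\psi$, and a finite presentation of $Q$ on these generators. The groups $Q$, $Q\wr\Sym(Y)$ and $Q\wr\Sym(Z)$ are finitely generated and virtually nilpotent, so (F3) applies to them. A value of $\lambda$ is found by searching for a word in the generators of $\overline{\psi(L)}$.

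The \emph{hull} of finitely many left cosets $q_iP_i$ in $Q$ is the least left coset containing them. It equals $q_1\gp{P_i,\,q_1^{-1}q_i\mbox{ for all }i}$. The hull of the empty family is empty.

The input is a finite generating set of a subgroup $\Delta_0\le G\times G$.

\medskip\noindent
\textbf{Step 1.}
Find a finite family $\CF$ of finitely generated subgroups of $L\times L$ with the following property. Every child $\Delta'$ of $\Delta_0$, or of a member of $\CF$, can be written as
\begin{equation}\label{eq:closure}
\Delta'=(a,b)^{-1}\Delta''(a,b)\qquad\mbox{with }\Delta''\in\CF,\ a,b\in L.
\end{equation}
Such a family exists by Theorem \ref{th:structure}(iii): take one descendant of a child of $\Delta_0$ from each conjugacy class that occurs. Generators of children are computable. An equality \eqref{eq:closure} is certified by expressing the generators of each side as words in those of the other. So an exhaustive search finds $\CF$ together with one equality \eqref{eq:closure} for each child. For these equalities
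$$
C_L(\Delta')=a^{-1}C_L(\Delta'')\,b.
$$
Let $c$ be the largest length of the elements $a$ and $b$ found.

\medskip\noindent
\textbf{Step 2.}
For $\Delta\in\CF$, let $D(\Delta)$ be the hull of the points $\overline x$ with $x\in C_L(\Delta)$ and $|x|\le4c+1$. At every stage we extend $D$ to the children by $D(\Delta')=\overline a^{\,-1}D(\Delta'')\,\overline b$.

\medskip\noindent
\textbf{Step 3.}
For each $\Delta\in\CF$, replace $D(\Delta)$ with the hull of $D(\Delta)$ and of the nonempty sets among
\begin{equation}\label{eq:update}
\lambda\Bigl(\overline{\psi(L)}\cap\Theta_\pi\bigl(D(\Delta_{\pi y_1,y_1}),\ldots,D(\Delta_{\pi y_t,y_t})\bigr)\Bigr).
\end{equation}
Here $\pi\in\Sym(Y)$ is admissible for $\Delta$, and the $y_i$ are orbit representatives as above. The nonempty sets \eqref{eq:update} are cosets, and they are computable by (F3). Repeat this step until no set $D(\Delta)$ changes.

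\medskip\noindent
\textbf{Step 4.}
Answer YES if $\overline G$ meets $\Theta_\pi\bigl(D((\Delta_0)_{\pi z_1,z_1}),\ldots,D((\Delta_0)_{\pi z_t,z_t})\bigr)$ for some $\pi\in\Sym(Z)$ admissible for $\Delta_0$. Otherwise answer NO.

\begin{theorem}\label{th:main}
Let $H$ be a finitely generated level-transitive group of bounded automata, and let $G$ be a subgroup of finite index in $H$. Then $\SCP(G)$ and $\CPr(G)$ are decidable.
\end{theorem}

\begin{proof}
If $H$ is virtually abelian, then an instance of $\SCP(G)$ reduces to finitely many systems of linear equations over $\MZ$, one for each coset of a free abelian normal subgroup of finite index. Otherwise we run the algorithm above.

The successive values of each $D(\Delta)$ form an ascending chain of cosets. Such a chain stabilizes by (F3), so Step 3 terminates. We claim that at the end $D(\Delta)=Q(\Delta)$ for all $\Delta\in\CF$.

The set $Q(\Delta)$ is empty or a coset, so it contains the hull of any cosets that lie in it. Together with Proposition \ref{pr:lifting}, this shows that $D(\Delta)\subseteq Q(\Delta)$ at every stage.

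Conversely, we show by induction on $|x|$, for all $\Delta\in\CF$ at once, that $x\in C_L(\Delta)$ implies $\overline x\in D(\Delta)$. If $|x|\le4c+1$, this holds by Step 2. Let $|x|>4c+1$, and let $\pi$ be the permutation of $\psi(x)$. Then $x_{y_i}\in C_L(\Delta')$ for $\Delta'=\Delta_{\pi y_i,y_i}$. In the notation of \eqref{eq:closure}, the element $ax_{y_i}b^{-1}$ lies in $C_L(\Delta'')$, and
$$
|ax_{y_i}b^{-1}|\le\tfrac12(|x|+1)+2c<|x|.
$$
By induction $\overline{x_{y_i}}\in D(\Delta')$ for every $i$. So $\overline x$ belongs to the set \eqref{eq:update}. That set is contained in $D(\Delta)$, because Step 3 has stopped.

The claim is proved, and the answer in Step 4 is correct by Proposition \ref{pr:lifting}.
\end{proof}

The iterated monodromy group of a post-critically finite polynomial has a faithful level-transitive action generated by finitely many bounded automata, see \cite[Chapter 6]{Nek}. This gives the following.

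\begin{corollary}
The conjugacy problem and the simultaneous conjugacy problem are decidable in the iterated monodromy group of every post-critically finite complex polynomial of degree at least two.
\qed
\end{corollary}

\section{Complexity of the conjugacy problem}
\label{se:complexity}

A group $G\le\Aut(\CT)$ is \emph{self-replicating} if it contains the sections of its elements, is transitive on $X$, and satisfies $G(x)=G$ for $x\in X$. Such a group is level-transitive, and taking sections defines a splitting $\psi:G\to G\wr\Sym(X)$. The group is \emph{regular branch} if it has a normal subgroup $K$ of finite index with $K^X\le\psi(K)$.

\subsection{Upper bound}

\begin{proposition}\label{pr:upper}
If $G\le\Pol(0)$ is finitely generated, self-replicating and regular branch, then $\CPr(G)$ is in $\PSPACE$.
\end{proposition}

\begin{proof}
By \cite{Sidki}, every sufficiently deep section of a bounded automaton is of one of two kinds. It is either \emph{finitary}, which means that all of its deep sections are trivial, or \emph{directed}, which means that it is nontrivial and equal to one of its own proper sections. A directed element has exactly one non-finitary section on the first level, and that section is directed.

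Since $G=G(v)$ for all $v$, the group $G$ is generated by the deep sections of its generators. So it has a finite symmetric generating set, closed under sections, that consists of finitary and directed elements. The finitary ones generate a finite group $F$. We write elements as words $f_0s_1f_1\ldots s_kf_k$ with $f_i\in F$ and $s_i$ directed, and call $k$ the \emph{weight} of the word.

Take $L=G$, so that $Q=G/K$ is finite. A \emph{goal} is a triple $(g,h,q)$ of two words and an element of $Q$. It is \emph{true} if $q\in Q(\gp{(g,h)})$, and its weight is the sum of the weights of $g$ and $h$. Let $\pi$ be admissible, and let $x_1,\ldots,x_t$ represent the cycles of $h$ on $X$, of lengths $k_1,\ldots,k_t$. The corresponding children of $\gp{(g,h)}$ are generated by the pairs
\begin{equation}\label{eq:returns}
\bigl(g^{k_i}|_{\pi x_i},\ h^{k_i}|_{x_i}\bigr),\qquad i=1,\ldots,t.
\end{equation}
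Compute these words letter by letter. Each directed letter of $g$ or $h$ contributes exactly one directed letter to the list \eqref{eq:returns}. So the total weight is preserved.

Consider the following nondeterministic procedure. Given $g$ and $h$, it guesses $q$ and starts with a list containing the goal $(g,h,q)$. There are finitely many goals of weight $0$. Whenever one appears, it is checked against a table and removed, and the procedure rejects if it is false. At each step the procedure picks a goal $(g,h,q)$ from the list and does one of two things.
\begin{itemize}
\item It guesses an element $x$ of the nucleus, checks that $gx=xh$ and $\overline x=q$, and removes the goal.
\item It guesses an element of $\lambda^{-1}(q)$ with an admissible permutation $\pi$, and checks that its coordinates $q_x$ satisfy the equalities in \eqref{eq:Theta}. It then replaces the goal with the $t$ goals formed by the pairs \eqref{eq:returns} and the elements $q_{x_i}$.
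\end{itemize}
The procedure accepts when the list is empty.

By Proposition \ref{pr:lifting}, it accepts only conjugate pairs. Conversely, given a conjugator, the procedure can follow its sections. It then accepts, because all deep sections lie in the nucleus. The total weight of the list never grows, so the list has linear size. The checks need only the word problem and computations in finite groups. Thus polynomial space suffices, and Savitch's theorem \cite{Savitch} removes the nondeterminism.
\end{proof}

For the lower bound we simulate a machine by the passage from $g$ to $g^k|_x$. Simulations by iterated sections were used by Gillibert \cite{Gil} and by Bartholdi and Mitrofanov \cite{BM} to prove undecidability of the order problem in automaton groups. With bounded automata the number of directed letters cannot grow. We therefore treat these letters as cards that can only be dealt and picked up.

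\subsection{A card shuffling machine}

A \emph{cyclic automaton} is a deterministic machine with finitely many states and a circular tape of bits. At each step it reads the current cell, rewrites it, changes its state, and moves to the next cell. There is a cyclic automaton whose halting problem, on tapes of length $n=2^k-1$ with $k\ge3$, is $\PSPACE$-hard. To obtain one, take a deterministic linear bounded automaton with a $\PSPACE$-hard halting problem. Write its configuration between end markers, code each symbol by a block of bits that begins with $1$, and fill the spare cells with zeros. A finite control that holds three blocks in memory and writes with this delay can update the configuration once in each revolution. We fix such a cyclic automaton.

A \emph{deck} is a word $D=c_0c_1c_2\ldots$ over $\{0,1\}$, possibly empty. Its \emph{piles} are
$$
D^0=c_0c_2c_4\ldots,\qquad D^1=c_1c_3c_5\ldots
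$$
Our machine has four decks $(D_1,D_2,D_3,D_4)=(A,B,A',B')$. The word $T=AB$ has length $n$, the word $A'B'$ is its bitwise complement, and $|A|=|A'|$. There are three moves, each applied to both $(A,B)$ and $(A',B')$:
\begin{align*}
\mbox{I (for $|A|=1$):}\qquad&(A,B)\mapsto(A^1B^0,\ A^0B^1),\\
\mbox{II (for $|A|$ odd):}\qquad&(A,B)\mapsto(A^0,\ B^1A^1B^0),\\
\mbox{III (for $|A|$ even):}\qquad&(A,B)\mapsto(A^0,\ B^0A^1B^1).
\end{align*}
Move I replaces $T$ with $T^1T^0$, and the other two replace it with $T^0T^1$. These are inverse perfect shuffles, cf.\ \cite{DGK}. As $n$ is odd, move I sends the card in position $i\in\MZ/n$ to position $(i-1)/2$, and the other two send it to position $i/2$.

A \emph{round} starts with $|A|=1$ and consists of move I, move II, and $k-2$ moves III. During a round $|A|$ takes the values
$$
1,\quad2^{k-1}-1,\quad2^{k-2},\quad2^{k-3},\quad\ldots,\quad2,\quad1,
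$$
and position $i$ goes to $(i-1)/2^k=i-1$. So a round rotates the tape $T$ by one cell and leaves the new current cell alone in $A$. Exchanging $A$ and $A'$ just before move I flips the current cell.

To steer the rounds we need a little information about $A$. Let $\Omega=\MZ/4\times\MZ/2$. For $c\in\{0,1\}$ define a permutation of $\Omega$ by
$$
\gamma_c(0,j)=(1,j+c),\qquad\gamma_c(i,j)=(i+1,j)\quad(i\ne0).
$$
Let $\gamma_A$ be the composition of the $\gamma_c$ over the cards of $A$, with the first card applied first. It lies in $\MZ/2\wr\MZ/4$, so $\gamma_A^8=1$. Put $p(A)=\gamma_A(0,0)$. The first coordinate of $p(A)$ is $|A|\bmod4$. If $|A|=2$, then the second coordinate is the first card of $A$.

The finite set $\CS$ of \emph{control states} consists of a halting state and the symbols $(\omega,b,\mathrm I)$, $(\omega,\mathrm{II})$ and $(\omega,\mathrm{III})$. Here $\omega$ is a non-halting state of the cyclic automaton and $b$ is a bit. The machine acts as follows.
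\begin{itemize}
\item In state $(\omega,b,\mathrm I)$, suppose that the cyclic automaton, reading $b$ in state $\omega$, writes $b'$ and enters $\omega'$. The machine exchanges $A$ and $A'$ if $b'\ne b$, and makes move I. It enters $(\omega',\mathrm{II})$, or the halting state if $\omega'$ is halting.
\item In state $(\omega,\mathrm{II})$ it makes move II and enters $(\omega,\mathrm{III})$.
\item In state $(\omega,\mathrm{III})$ it makes move III. If $p(A)=(2,b)$ before the move, it enters $(\omega,b,\mathrm I)$. Otherwise it keeps its state.
\end{itemize}
Start with the input tape as $T$, with its first cell $b$ as $A$, and in the state $(\omega_0,b,\mathrm I)$, where $\omega_0$ is the initial state. Then each round performs one step of the cyclic automaton. So it is $\PSPACE$-hard to decide whether the machine halts. We will use only two features of this machine.
\begin{itemize}
\item[(M1)] A non-halting state $s$ determines the parities of $|D_1|,\ldots,|D_4|$. It also determines how the four new decks are concatenated from the eight piles $D_j^\varepsilon$, each pile being used once.
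\item[(M2)] The next state is $\nu(s,p(D_1))$ for a fixed function $\nu:\CS\times\Omega\to\CS$.
\end{itemize}

\subsection{Simulation by bounded automata}

Put
$$
X_0=\{0,1,0',1'\}\sqcup(\{1,\ldots,8\}\times\Omega),\qquad J=\{o,i_1,\ldots,i_8\}\sqcup(\CS\times\Omega).
$$
Let $X_1,\ldots,X_4$ be copies of $X_0$, and write $x^{(j)}$ for the copy in $X_j$ of $x\in X_0$. Our alphabet is
$$
X=X_0\sqcup X_1\sqcup\dots\sqcup X_4\sqcup J.
$$
We regard a permutation of $X$ as an automorphism with trivial sections on the first level. Let $m_j$ exchange $x$ and $x^{(j)}$ for all $x\in X_0$. Let $\sigma_c$ act on $X_0$ as $(0\,1)(0'\,1')$ and as $\gamma_c$ on each of the eight copies of $\Omega$, and let it fix all other letters. These permutations are even.

Even permutations $f_s$, $s\in\CS$, will be chosen below. Define bounded automata $a_0$, $a_1$ and $e$ as follows, where all first-level sections that are not listed are trivial.
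\begin{itemize}
\item $a_c$ acts on $X$ as $\sigma_c$, and $a_c|_0=a_c$.
\item $e$ acts trivially on $X$, and
$$
e|_o=e,\qquad e|_{i_{2j-1}}=e|_{i_{2j}}=m_j,\qquad e|_{(s,p)}=f_{\nu(s,p)}.
$$
\end{itemize}
For a deck $D=c_0\ldots c_{l-1}$ put $a_D=a_{c_{l-1}}\cdots a_{c_0}$. To the configuration with state $s$ and decks $D_1,\ldots,D_4$ assign the element
$$
w=uf_s,\qquad\mbox{where }u=e\,(m_4a_{D_4}m_4)\cdots(m_1a_{D_1}m_1).
$$
The element $u$ fixes $J$ pointwise and has the same sections there as $e$. On $X_j$ it acts as $a_{D_j}$ acts on $X_0$, with the same sections. In particular, for $\varepsilon\in\{0,1\}$, $1\le l\le8$ and $p\in\Omega$,
\begin{align}
u(\varepsilon^{(j)})&=(\varepsilon+|D_j|\bmod2)^{(j)},&u|_{\varepsilon^{(j)}}&=a_{D_j^\varepsilon},\label{eq:deal}\\
u\bigl((l,p)^{(1)}\bigr)&=(l,\gamma_{D_1}(p))^{(1)},&u|_{(l,p)^{(1)}}&=1.\label{eq:read}
\end{align}

For the halting state put $f_s=1$. For any other state $s$ we define $f_s$ in two parts. First, writing $\mathbf0=(0,0)\in\Omega$, let
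$$
o\mapsto(1,\mathbf0)^{(1)},\qquad(1,p)^{(1)}\mapsto(s,p)\mapsto(2,p)^{(1)},\qquad(l,p)^{(1)}\mapsto(l+1,p)^{(1)}
$$
for all $p\in\Omega$ and $2\le l\le7$. Second, form the following list of letters, which we call \emph{stations}:
$$
i_1,\ P_1,\ i_2,\ i_3,\ P_2,\ i_4,\ i_5,\ P_3,\ i_6,\ i_7,\ P_4,\ i_8,\ o.
$$
Here $P_l$ lists in order the piles that make up the new $l$-th deck, the pile $D_j^\varepsilon$ being represented by the letter $\varepsilon^{(j)}$. Let $f_s$ send $(8,\mathbf0)^{(1)}$ to the first station. For each station $x$ except the last, let it send $u(x)$ to the next station. By (M1) and \eqref{eq:deal}, this rule depends only on $s$.

The two parts together define an injective partial map on $X$. We extend it to an even permutation $f_s$. This is possible because the map is undefined on $X_0$.

\begin{lemma}\label{le:simulation}
Let $w$ be the element assigned to the initial configuration, and let $\zeta=ooo\ldots\in X^\omega$. The orbit of $\zeta$ under $\gp w$ is finite if and only if the machine halts. If it is finite, then no prime greater than $|X|$ divides its length.
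\end{lemma}

\begin{proof}
Let $w=uf_s$ be assigned to a non-halting configuration, and follow the letter $o$ under the powers of $w$. By \eqref{eq:read}, the first application of $w$ takes it to $(1,p(D_1))^{(1)}$. The second takes it to $(s,p(D_1))$ and contributes the section $f_{s'}$, where $s'$ is the next state by (M2). The next seven applications have trivial sections. They end at $(8,\mathbf0)^{(1)}$, because $\gamma_{D_1}^8=1$.

After that the stations are visited in order, and the letter first returns to $o$ at the last station. The stations contribute $m_1$, the piles of the first new deck, $m_1$, $m_2$, the piles of the second new deck, and so on, and finally $e$. Later contributions are multiplied on the left. So the cycle of $o$ under $w$ has some length $k$ with $1<k\le|X|$, and $w^k|_o$ is the element assigned to the next configuration.

If the configuration is halting, then $w$ fixes $o$ and $w|_o=e$. Hence $w$ fixes $\zeta$.

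The length of the orbit of the vertex $o^m$ is the product of the first $m$ cycle lengths obtained in this way. The lemma follows.
\end{proof}

Finiteness of orbits is decidable for bounded automata, see \cite{BW,Bar}. Lemma \ref{le:simulation} shows that it is $\PSPACE$-hard already for cyclic subgroups of a fixed group and for a fixed point of the boundary.

\subsection{From orbits to conjugacy}

Add four letters to the alphabet: $\widehat X=X\sqcup\{\alpha_1,\ldots,\alpha_4\}$. Extend the generators of
$$
G_0=\gp{\Alt(X),a_0,a_1,e}
$$
so that they fix the new letters and have trivial sections there. Then $g(v\alpha_iv')=g(v)\alpha_iv'$ for $g\in G_0$ and $v\in X^\ast$. Put $\tau=(\alpha_1\,\alpha_2)(\alpha_3\,\alpha_4)$. Define further bounded automata, again with the unlisted sections trivial.
\begin{itemize}
\item $z$ acts on $\widehat X$ as $\tau$, and $z|_o=z$.
\item For $\sigma\in\Alt(\widehat X)$, the element $b_\sigma$ acts trivially on $\widehat X$, and $b_\sigma|_o=b_\sigma$, $b_\sigma|_{\alpha_1}=\sigma$.
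\end{itemize}
Let $G$ be the group generated by $\Alt(\widehat X)$, $a_0$, $a_1$, $e$, $z$ and all the $b_\sigma$.

\begin{lemma}\label{le:wreath}
We have $\psi(G)=G\wr\Alt(\widehat X)$. In particular, $G$ is self-replicating and regular branch.
\end{lemma}

\begin{proof}
The inclusion $\subseteq$ holds for the generators. Write $x\ast g$ for the automorphism that acts as $g$ below the letter $x$ and trivially elsewhere. If $\pi\in\Alt(\widehat X)$ fixes $\alpha_1$ and moves $o$, then
$$
[b_\sigma,\pi b_{\sigma'}\pi^{-1}]=\alpha_1\ast[\sigma,\sigma'].
$$
The group $\Alt(\widehat X)$ is perfect, so $G$ contains the finite group $\Alt(\widehat X)\wr\Alt(\widehat X)$ acting on the first two letters. Each generator $g\in\{a_0,a_1,e,z,b_\sigma\}$ differs from $0\ast g$ or from $o\ast g$ by an element of this finite group. Hence $x\ast g\in G$ for every letter $x$ and every generator $g$.
\end{proof}

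\begin{lemma}\label{le:lamps}
Let $g\in G_0$ and $\zeta'=g'(\zeta)$, where $g'\in G_0$. The elements $g$ and $h=g\,z\,g'zg'^{-1}$ are conjugate in $G$ if and only if $\zeta$ and $\zeta'$ lie in the same orbit of $\gp g$.
\end{lemma}

\begin{proof}
For $\xi\in X^\omega$, let $z_\xi$ be the following automorphism. It applies $\tau$ to the first letter of a word that is not in $X$, provided that the part of the word before this letter is a prefix of $\xi$, and it changes nothing else. The $z_\xi$ are commuting involutions that fix $X^\omega$ pointwise. We have $z=z_\zeta$ and $fz_\xi f^{-1}=z_{f(\xi)}$ for $f\in G_0$. Thus $h=gz_\zeta z_{\zeta'}$.

Suppose that $\zeta'=g^k(\zeta)$. Put $x=z_{g(\zeta)}\cdots z_{g^k(\zeta)}$ if $k\ge0$, and $x=z_{g^{k+1}(\zeta)}\cdots z_\zeta$ if $k<0$. Then $x\in G$, and the product $(g^{-1}xg)x$ telescopes to $z_\zeta z_{\zeta'}$. So $x^{-1}gx=h$.

For the converse we construct a cocycle. For $f\in G$ and $\xi\in\widehat X^\omega$, let $\rho_m(f,\xi)$ be the permutation of $\widehat X$ induced by the section of $f$ at the prefix of $\xi$ of length $m$. Then
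$$
\rho_m(f_1f_2,\xi)=\rho_m(f_1,f_2(\xi))\,\rho_m(f_2,\xi).
$$
If $f$ is a generator, then $\rho_m(f,\xi)$ is eventually constant in $m$. Its eventual value is $\sigma_c$ for $(a_c,000\ldots)$, it is $\tau$ for $(z,\zeta)$, and it is trivial in all other cases. So for every $f\in G$ the eventual value exists, lies in $\Sym(X)\times\gp\tau$, and is trivial for all but finitely many $\xi$. Let $\chi(f,\xi)\in\MZ/2$ be its projection to $\gp\tau$. Then
$$
\chi(f_1f_2,\xi)=\chi(f_1,f_2(\xi))+\chi(f_2,\xi),
$$
and $\chi$ vanishes on $G_0$.

Suppose that $\zeta'$ is not in the orbit $O$ of $\zeta$ under $\gp g$. On $O$ the element $h$ acts as $g$ does, and $\chi(h,\xi)=1$ only for $\xi=\zeta$. If $xh=gx$ for some $x\in G$, then
$$
\chi(h,\xi)=\chi(x,\xi)+\chi(x,g(\xi))\qquad\mbox{for all }\xi\in O.
$$
Only finitely many terms are nonzero, and summing over $O$ gives $1=0$.
\end{proof}

\begin{theorem}\label{th:pspace}
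The conjugacy problem of every finitely generated self-replicating regular branch group of bounded automata is in $\PSPACE$. For the group $G$ constructed above it is $\PSPACE$-complete.
\end{theorem}

\begin{proof}
By Proposition \ref{pr:upper} and Lemma \ref{le:wreath}, only hardness remains to be proved. Fix a prime $r>|X|$. From an input tape of length $n$ we compute the element $w\in G_0$ assigned to the initial configuration. It is given by a word of length $O(n)$.

If the machine halts, then by Lemma \ref{le:simulation} the orbit of $\zeta$ under $\gp w$ has finite length prime to $r$. So $\zeta$ and $w(\zeta)$ lie in the same orbit of $\gp{w^r}$. If the machine does not halt, then the orbit is infinite, and these two points lie in different orbits of $\gp{w^r}$. By Lemma \ref{le:lamps}, the machine halts if and only if
$$
w^r\qquad\mbox{and}\qquad w^r\,z\,wzw^{-1}
$$
are conjugate in $G$.
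\end{proof}

\begin{thebibliography}{99}

\bibitem{Bar}
L.~Bartholdi.
\newblock Automatic actions I. Bounded automata and orbits.
\newblock arXiv:2606.08101, 2026.

\bibitem{BM}
L.~Bartholdi and I.~Mitrofanov.
\newblock The word and order problems for self-similar and automata groups.
\newblock {\em Groups Geom. Dyn.}, 14(2):705--728, 2020.

\bibitem{BCRS}
G.~Baumslag, F.~B. Cannonito, D.~J.~S. Robinson, and D.~Segal.
\newblock The algorithmic theory of polycyclic-by-finite groups.
\newblock {\em J. Algebra}, 142:118--149, 1991.

\bibitem{BS}
A.~Bishop and E.~Schesler.
\newblock A branch group with unsolvable conjugacy problem.
\newblock arXiv:2509.12161, 2025.

\bibitem{BBSZ}
I.~V. Bondarenko, N.~V. Bondarenko, S.~N. Sidki, and F.~R. Zapata.
\newblock On the conjugacy problem for finite-state automorphisms of regular rooted trees. With an appendix by R.~M. Jungers.
\newblock {\em Groups Geom. Dyn.}, 7(2):323--355, 2013.

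\bibitem{BN}
I.~Bondarenko and V.~Nekrashevych.
\newblock Post-critically finite self-similar groups.
\newblock {\em Algebra Discrete Math.}, (4):21--32, 2003.

\bibitem{BW}
I.~Bondarenko and J.~Ph. W\"achter.
\newblock On orbits and the finiteness of bounded automaton groups.
\newblock arXiv:1912.06897, 2019.

\bibitem{CSC}
T.~Coulhon and L.~Saloff-Coste.
\newblock Isop\'erim\'etrie pour les groupes et les vari\'et\'es.
\newblock {\em Rev. Mat. Iberoamericana}, 9:293--314, 1993.

\bibitem{DGK}
P.~Diaconis, R.~L. Graham, and W.~M. Kantor.
\newblock The mathematics of perfect shuffles.
\newblock {\em Adv. in Appl. Math.}, 4:175--196, 1983.

\bibitem{Fr}
D.~Francoeur.
\newblock On maximal subgroups of infinite index in branch and weakly branch groups.
\newblock arXiv:2004.01696, 2020.

\bibitem{Gil}
P.~Gillibert.
\newblock An automaton group with undecidable order and Engel problems.
\newblock {\em J. Algebra}, 497:363--392, 2018.

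\bibitem{Gr}
R.~I. Grigorchuk.
\newblock Just infinite branch groups.
\newblock In {\em New Horizons in pro-$p$ Groups}, pages 121--179. Birkh\"auser, 2000.

\bibitem{GW}
R.~I. Grigorchuk and J.~S. Wilson.
\newblock The conjugacy problem for certain branch groups.
\newblock {\em Proc. Steklov Inst. Math.}, 231:204--219, 2000.

\bibitem{GZ}
R.~I. Grigorchuk and A.~\.Zuk.
\newblock Spectral properties of a torsion-free weakly branch group defined by a three state automaton.
\newblock {\em Contemp. Math.}, 298:57--82, 2002.

\bibitem{JNS}
K.~Juschenko, V.~Nekrashevych, and M.~de~la Salle.
\newblock Extensions of amenable groups by recurrent groupoids.
\newblock {\em Invent. Math.}, 206:837--867, 2016.

\bibitem{KMS}
D.~Kahrobaei, A.~A. Malik, and D.~Savchuk.
\newblock Contracting self-similar groups in group-based cryptography.
\newblock arXiv:2408.14355, 2024.

\bibitem{LW}
J.~C. Lennox and J.~S. Wilson.
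\newblock On products of subgroups in polycyclic groups.
\newblock {\em Arch. Math.}, 33:305--309, 1979.

\bibitem{Leonov}
Yu.~G. Leonov.
\newblock The conjugacy problem in a class of 2-groups.
\newblock {\em Mat. Zametki}, 64:573--583, 1998.

\bibitem{LMU}
I.~Lysenok, A.~Myasnikov, and A.~Ushakov.
\newblock The conjugacy problem in the Grigorchuk group is polynomial time decidable.
\newblock {\em Groups Geom. Dyn.}, 4(4):813--833, 2010.

\bibitem{MNZ}
N.~Matte~Bon, V.~Nekrashevych, and T.~Zheng.
\newblock Commensurating actions and self-similar groups.
\newblock arXiv:2607.13776, 2026.

\bibitem{MSU}
M.~Modi, M.~Seedhom, and A.~Ushakov.
\newblock Linear time algorithm for the conjugacy problem in the first Grigorchuk group.
\newblock arXiv:2011.04028, 2020.

\bibitem{Nek}
V.~Nekrashevych.
\newblock {\em Self-similar groups}, volume 117 of {\em Mathematical Surveys and Monographs}.
\newblock Amer. Math. Soc., 2005.

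\bibitem{Rozhkov}
A.~V. Rozhkov.
\newblock The conjugacy problem in an automorphism group of an infinite tree.
\newblock {\em Mat. Zametki}, 64:592--597, 1998.

\bibitem{Savitch}
W.~J. Savitch.
\newblock Relationships between nondeterministic and deterministic tape complexities.
\newblock {\em J. Comput. System Sci.}, 4:177--192, 1970.

\bibitem{Sidki}
S.~Sidki.
\newblock Automorphisms of one-rooted trees: growth, circuit structure, and acyclicity.
\newblock {\em J. Math. Sci.}, 100:1925--1943, 2000.

\bibitem{SV}
Z.~\v{S}uni\'c and E.~Ventura.
\newblock The conjugacy problem in automaton groups is not solvable.
\newblock {\em J. Algebra}, 364:148--154, 2012.

\bibitem{WW}
J.~Ph. W\"achter and A.~Wei{\ss}.
\newblock An automaton group with PSPACE-complete word problem.
\newblock arXiv:1906.03424, 2019.

\bibitem{WvdD}
A.~J. Wilkie and L.~van~den Dries.
\newblock An effective bound for groups of linear growth.
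\newblock {\em Arch. Math.}, 42:391--396, 1984.

\bibitem{WZ}
J.~S. Wilson and P.~A. Zalesskii.
\newblock Conjugacy separability of certain torsion groups.
\newblock {\em Arch. Math.}, 68:441--449, 1997.

\end{thebibliography}
\end{document}
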